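\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{theorem}

\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Tr}{Tr}
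\DeclareMathOperator{\length}{length}

\begin{document}

\title[A linear bound for Seshadri constants]{A linear bound for Seshadri constants of adjoint divisors in characteristic $p>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be an ample divisor on a smooth projective $n$-fold $X$ in characteristic $p>0$. Fujita's freeness conjecture fails in this setting. We show that its numerical consequence holds with a bound linear in $n$: for $m\geq 202n$, the divisor $K_X+mL$ has Seshadri constant greater than $1$ at every point. We deduce quadratic bounds for very ampleness which do not depend on $p$. For example, if $K_X$ is ample, then $mK_X$ is very ample for $m\geq 113n^2$. In place of resolution of singularities and Kawamata--Viehweg vanishing, the proof uses filtrations that are compatible with the trace of Frobenius.
\end{abstract}

\maketitle

\section{Introduction}

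Let $X$ be a smooth projective variety of dimension $n$ and let $L$ be an ample divisor. Over the complex numbers, Fujita's freeness conjecture asserts that $K_X+mL$ is globally generated for $m\geq n+1$. Angehrn and Siu proved this with a quadratic bound on $m$ \cite{AS}, Han with a linear one \cite{Han}, and the conjectured bound is obtained in \cite{OAI}. These theorems have a numerical consequence, expressed by the \emph{Seshadri constant}
\[
\eps(M;x)=\inf_{C\ni x}\frac{M\cdot C}{\mult_x C}
\]
of an ample divisor $M$, where $C$ runs over the integral curves through $x$. If $M$ is globally generated then $\eps(M;x)\geq 1$. Hence $\eps(K_X+mL;x)\geq 1$ for every $x$ as soon as $m\geq n+2$.

In characteristic $p>0$ Fujita's conjecture is false. Gu, Zhang and Zhang showed that no single $m$ makes $K_X+mL$ globally generated on all surfaces \cite{GZZ}. Murayama conjectured that a weak numerical statement survives: some divisor $aK_X+bL$ should have Seshadri constants at least $c>0$, where $a,b,c$ depend only on $n$ \cite[Conjecture 1.3.1]{Mur}. He settled the case of surfaces, and further results on surfaces and threefolds are due to R\"osler \cite{Ro}. Our concern is the size of such constants. We prove that one may take $a=c=1$ and $b$ linear in $n$, just as over $\mathbb C$.

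\begin{theorem*}[Corollary \ref{cor.Adjoint}]
Suppose that $X$ is a smooth projective $n$-fold over an algebraically closed field of characteristic $p>0$ and that $L$ is an ample divisor. If $m\geq 202n$, then
\[
\eps(K_X+mL;x)>1\quad\text{for every }x\in X.
\]
\end{theorem*}

Projective space shows that linear growth is the best possible. Combining our estimates with a criterion of Musta\c{t}\u{a} and Schwede \cite{MS}, we obtain bounds for very ampleness of the same order as the Angehrn--Siu bound for freeness.

\begin{theorem*}[Corollary \ref{cor.VeryAmple}]
With $X$ and $L$ as above, the following divisors are very ample:
\begin{itemize}
\item[(i)] $(2n+1)K_X+404n^2L$;
\item[(ii)] $K_X+mL$ for $m\geq 2n(\tau+55n)$, if $\tau\geq0$ and $\tau L-K_X$ is nef;
\item[(iii)] $mK_X$ for $m\geq 113n^2$, if $K_X$ is ample;
\item[(iv)] $mL$ for $m\geq 110n^2$, if $-K_X$ is nef.
\end{itemize}
\end{theorem*}

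For pluricanonical systems on surfaces in characteristic $p$, much sharper bounds go back to Ekedahl \cite{Ek}. For birationality statements on threefolds, see \cite{Zh}.

Both theorems come from a single inequality, Theorem \ref{thm.Main}. Let us describe how it arises. Fix $x\in X$, and let $Z_s$ be the common zero locus of the sections of the divisors $jL$ which vanish at $x$ to order greater than $sj$. If $\eps(L;x)$ is small, then $Z_s$ has positive dimension for some small $s$. We show in Theorem \ref{thm.Base} that a section of $jL$ vanishing at $x$ to order greater than $sj+q(n+\kappa s)$ lies in the Frobenius power $\mathcal I_{Z_s}^{[q]}$. Here $\kappa$ is linear in $n$ and in the slope of $K_X$ with respect to $L$. So vanishing at $x$ forces vanishing on a thick neighborhood of $Z_s$. In Section \ref{sec.Seshadri} we count conditions and find that, for small $s$, this is more than vanishing at one point can impose.

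If $\kappa$ is allowed to depend on a very ample multiple of $L$, then Theorem \ref{thm.Base} follows from the technique of applying the trace of Frobenius to global sections, as in the work of Keeler \cite{Ke}, Schwede \cite[Theorem 4.3]{Sch} and Musta\c{t}\u{a} \cite{Mu}. To remove that dependence we minimize an exponential functional. Here we adapt the scheme of \cite{OAI}, in which a tangential first variation and a uniform estimate for restricted linear series show that a minimizing valuation is centered at a point. We replace valuations by filtrations, and the log discrepancy by a \emph{weight} defined through Frobenius. The device of cutting at a smooth point and then passing to a limit is that of Angehrn and Siu.

We close in Section \ref{sec.Comments} with some remarks on the sharpness of the results.

\section{Preliminaries}
\label{sec.Prelim}

We work over an algebraically closed field $k$ of characteristic $p>0$. Varieties are integral, points are closed, and $X$ is a smooth projective variety of dimension $n\geq 1$. The letters $q$ and $Q$ always denote powers of $p$, and $e$ is the base of the natural logarithm. We use the following known results.

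\begin{theorem}[{\cite[Corollary 3.2]{MS}}]
\label{thm.MS}
If $M$ is an ample divisor with $\eps(M;x)>2n$ for all $x\in X$, then $K_X+M$ is very ample.
\end{theorem}

\begin{theorem}[\cite{Mo}, \cite{Fu}]
\label{thm.MoriFujita}
Suppose that $M$ is an ample divisor on $X$.
\begin{itemize}
\item[(a)] $K_X+(n+1)M$ is nef.
\item[(b)] There is an $m_0$ such that $mM+P$ is globally generated for all $m\geq m_0$ and all nef divisors $P$.
\end{itemize}
\end{theorem}

Part (a) follows from Mori's cone theorem. Part (b) follows from Fujita vanishing and Castelnuovo--Mumford regularity.

\begin{theorem}[{\cite[Proposition 4.5]{TW}, \cite{Le}}]
\label{thm.TW}
Suppose that $(\cO,\fm)$ is an $F$-finite regular local ring of dimension $c\geq1$ and that $\fb$ is an $\fm$-primary ideal. If $\gamma>0$ and $\fb^i\subseteq \fm^{[q]}$ whenever $i>\gamma q$, then
\[
\length(\cO/\fb)\geq \frac{(c/\gamma)^c}{c!}.
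\]
\end{theorem}

Indeed, the hypothesis implies that the $F$-pure threshold of $\fb$ is at most $\gamma$. By \cite{TW} the multiplicity of $\fb$ is then at least $(c/\gamma)^c$, and by Lech's inequality it is at most $c!\length(\cO/\fb)$.

For the rest of this section, $U=\operatorname{Spec}B$ is a non-empty affine open subset of $X$. An additive map $\phi:B\to B$ is \emph{$q^{-1}$-linear} if $\phi(u^qf)=u\phi(f)$ for all $u,f\in B$. Such maps extend to localizations. Since $B$ is locally free over $B^q$, an element $f$ lies in the Frobenius power $I^{[q]}$ of an ideal $I$ if and only if $\phi(f)\in I$ for all $q^{-1}$-linear $\phi$. For the same reason, for each $Q$ there is a $Q^{-1}$-linear map $\chi_Q$ with $\chi_Q(1)=1$. Note that $\phi\chi_Q$ is $(qQ)^{-1}$-linear and that $\phi(f)=\phi\chi_Q(f^Q)$.

\begin{definition}
An \emph{order function} is a map $h:B\to[0,\infty]$ such that $h(0)=\infty$, $h(1)=0$ and
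\[
h(f+f')\geq\min\{h(f),h(f')\},\qquad h(ff')\geq h(f)+h(f').
\]
It defines ideals $\fa_t=\{h\geq t\}$ and $\fa_{>t}=\{h>t\}$. The \emph{support} $\Supp h$ is the zero locus of the proper ideal $\fa_{>0}$. For a real number $A\geq 0$, we say that $h$ has \emph{weight at most $A$} if
\[
h(\phi(f))\geq \frac{h(f)}{q}-A
\]
for all $f\in B$, all $q$ and all $q^{-1}$-linear maps $\phi$.
\end{definition}

All our order functions will have finite weight. They are then finite on non-zero elements, since $h(f)=\infty$ forces $f\in\bigcap_q\fa_{>0}^{[q]}=0$. If $E\subseteq B$ is a finite dimensional subspace, the \emph{jumps} $\lambda_1(h,E)\leq\dots\leq\lambda_{\dim E}(h,E)$ are defined by requiring that exactly $\dim(E\cap\fa_t)$ of them are at least $t$, for every $t$.

\begin{example}
\label{ex.Ord}
Let $z\in U$, and let $\fn\subseteq\cO_{X,z}$ be generated by $d$ members of a regular system of parameters. The $\fn$-adic order $\ord_{\fn}$ is an order function whose support contains $z$. It has weight at most $d$, because a monomial with exponents $a_1,\dots,a_d$ lies in $(\fn^i)^{[q]}$ for $i=\sum\lfloor a_l/q\rfloor\geq\sum a_l/q-d$. In particular, the order of vanishing $\ord_z$ has weight at most $n$.
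\end{example}

We need three ways of producing order functions. The first is the sum of filtrations used by Xu and Zhuang \cite{XZ}.

\begin{lemma}
\label{lem.Sum}
Suppose that $h$ and $h'$ have weights at most $A$ and $A'$, and that $z$ lies in both supports. Then there is an order function $h''\geq h+h'$ of weight at most $A+A'$ with $z\in\Supp h''$.
\end{lemma}

\begin{proof}
Let $h''(f)$ be the supremum of $\min_i(h+h')(f_i)$ over all finite decompositions $f=\sum f_i$. If $h''(f)>0$ then $f(z)=0$, and in particular $h''(1)=0$. The remaining properties follow by adding decompositions, multiplying them, and applying $\phi$ to each term.
\end{proof}

\begin{lemma}
\label{lem.Localize}
Suppose that $h$ has weight at most $A$ and that $\fp\supseteq\fa_{>0}$ is a prime ideal. Set
\[
h_{\fp}(f)=\sup\bigl\{h(uf^Q)/Q : u\in B\setminus\fp,\ Q\text{ a power of }p\bigr\}.
\]
Then $h_{\fp}\geq h$ is an order function of weight at most $A$, and $h_{\fp}(bf)=h_{\fp}(f)$ for $b\notin\fp$. Moreover $\{h_{\fp}>0\}\subseteq\fp$, with equality if $\fp$ is a minimal prime of $\fa_{>0}$.
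\end{lemma}

\begin{proof}
Replacing $(u,Q)$ by $(u^p,pQ)$, or multiplying $u$ by an element outside $\fp$, does not decrease $h(uf^Q)/Q$. So we may use the same pair $(u,Q)$ for two given elements, and the inequalities for sums and products follow. If $\phi$ is $q^{-1}$-linear, then $u\phi(f)=\phi\chi_Q(u^{qQ}f^Q)$. Hence
\[
h_{\fp}(\phi(f))\geq h(u\phi(f))\geq \frac{h(uf^Q)}{qQ}-A,
\]
which bounds the weight. The other assertions are immediate from the definition.
\end{proof}

The third construction plays the role of the generic limits in \cite{Bl}.

\begin{lemma}
\label{lem.Limit}
Suppose that $(h_i)$ is a family of order functions, that $h_i$ has weight at most $A_i$ with $(A_i)$ bounded, and that $z_i\in\Supp h_i$. Fix an ultrafilter on the index set, to which ``$\lim$'' and ``almost all'' refer. Let $y\in U$ be a point such that every element of $B$ vanishing at almost all $z_i$ vanishes at $y$. Then there is an order function $h$ of weight at most $\lim A_i$, with $y\in\Supp h$, such that
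\[
\lambda_l(h,E)\geq\lim\lambda_l(h_i,E)
\]
for every finite dimensional $E\subseteq B$ and every $l$. In particular, $h(f)\geq\lim h_i(f)$ for all $f\in B$.
\end{lemma}

\begin{proof}
Let $k^*$ be the ultrapower of $k$, an algebraically closed field. An element $\tilde f$ of $B\otimes_kk^*$ is represented by a family $(f_i)$ in a fixed finite dimensional subspace of $B$. Put $h^*(\tilde f)=\lim h_i(f_i)$. A $q^{-1}$-linear map $\phi$ acts on such families termwise, that is, by $b\otimes c\mapsto\phi(b)\otimes c^{1/q}$. The function $h^*$ satisfies the inequalities defining an order function of weight at most $\lim A_i$.

Consider the homomorphism $\operatorname{ev}:B\to k^*$ given by $f\mapsto(f(z_i))$. By hypothesis, evaluation at $y$ factors through $\operatorname{ev}(B)$. As $k$ is algebraically closed, the map $\operatorname{ev}(B)\to k$ extends to a homomorphism $\mathcal R\to k$, where $\mathcal R$ is a valuation ring of $k^*$ \cite[Theorem 5.21]{AM}. This gives a surjective reduction map $B\otimes_k\mathcal R\to B$. Let $h(f)$ be the supremum of $h^*$ on the preimages of $f$.

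The ring $\mathcal R$ is perfect, so each $\phi$ preserves $B\otimes_k\mathcal R$ and commutes with reduction. Thus $h$ inherits the inequalities satisfied by $h^*$. If $\tilde f=\sum b_l\otimes c_l\in B\otimes_k\mathcal R$ has $h^*(\tilde f)>0$, then $\sum\operatorname{ev}(b_l)c_l=0$, and so the reduction of $\tilde f$ vanishes at $y$. Therefore $h(1)=0$ and $y\in\Supp h$.

Finally, let $t<\lim\lambda_l(h_i,E)$. The ultraproduct of the spaces $E\cap\{h_i\geq t\}$ is a subspace of $E\otimes_kk^*$, of dimension at least $\dim E-l+1$, on which $h^*\geq t$. Its intersection with $E\otimes_k\mathcal R$ is a direct summand of the same rank, since $\mathcal R$ is a valuation ring. Reducing, we obtain a subspace of $E$ of that dimension on which $h\geq t$.
\end{proof}

\section{The trace on sections and an easy case}
\label{sec.Easy}

The following notation is in force until the end of the proof of Theorem \ref{thm.Main}.

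\begin{setting}
\label{set.Main}
Let $L$ be an ample divisor on $X$ and let $x\in X$. Fix an integer $r\geq1$ such that $rL-K_X$ is ample. Fix a real number $\mu\geq1$ such that $L^d\cdot V\geq\mu^d$ for every subvariety $V\subseteq X$ of dimension $d\geq1$; one can always take $\mu=1$. Put
\[
\kappa=r+1+\frac{13(n+2)}{\mu}.
\]
Write $R=\bigoplus_{j\geq0}R_j$ with $R_j=H^0(X,jL)$, and fix $j_1$ such that $j_1L$ is very ample. By a \emph{section} we mean a homogeneous element of $R$. For $s>0$ and $f\in R_j$, define
\[
g_s(f)=\ord_x(f)-sj,
\]
so that $g_s(ff')=g_s(f)+g_s(f')$. Let $Z_s\subseteq X$ be the common zero locus of all sections $f$ with $g_s(f)>0$, with its reduced structure. The sets $Z_s$ increase with $s$.
\end{setting}

Whenever we choose an affine open set $U=\operatorname{Spec}B$, we assume that $L$ and $K_X$ are trivialized on it, and we regard each $R_j$ as a subspace of $B$. The point $x$ need not lie in $U$.

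The next lemma records what the trace of Frobenius does to $g_s$. Its proof is the method of producing sections from twisted trace maps used in \cite{Ke} and \cite[Section 4]{Sch}.

\begin{lemma}
\label{lem.Trace}
Suppose that $y\in U$ and that $v_1,\dots,v_n\in R_{j_1}$ form a regular system of parameters at $y$. For all sufficiently large $q$ the following holds. Given a section $f$, there are sections $f_\alpha$, indexed by $\alpha\in\{0,\dots,q-1\}^n$, such that:
\begin{itemize}
\item[(a)] $f_\alpha=\phi_\alpha(v^\alpha f)$ for some $q^{-1}$-linear map $\phi_\alpha:B\to B$;
\item[(b)] $g_s(f_\alpha)\geq g_s(v^\alpha f)/q-n-(r+1)s$;
\item[(c)] for every $q^{-1}$-linear map $\phi$ on $\cO_{X,y}$, the element $\phi(f)$ lies in the ideal of $\cO_{X,y}$ generated by the $f_\alpha$.
\end{itemize}
\end{lemma}

\begin{proof}
By Theorem \ref{thm.MoriFujita}(b), we may take $q$ so large that $(q-1)(rL-K_X)+iL$ is globally generated for all $i\geq0$. Fix $\alpha$, let $j$ be the degree of $v^\alpha f$, and put $j'=\lceil j/q\rceil+r$. The divisor $(1-q)K_X+(qj'-j)L$ is of the above form, so it has a global section $u_\alpha$ which does not vanish at $y$. The trace of the $q$-th power Frobenius, twisted by $j'L-K_X$, gives a map
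\[
\Tr:H^0\bigl(X,(1-q)K_X+qj'L\bigr)\longrightarrow R_{j'}.
\]
Set $f_\alpha=\Tr(u_\alpha v^\alpha f)$.

In local trivializations $\Tr$ is $q^{-1}$-linear, which gives (a). Applying Example \ref{ex.Ord} near $x$, we get $\ord_x(f_\alpha)\geq\ord_x(v^\alpha f)/q-n$. Since $j'\leq j/q+r+1$, this gives (b). The elements $u_\alpha v^\alpha$ form a $k$-basis of $\cO_{X,y}/\fm_y^{[q]}$, hence a basis of $\cO_{X,y}$ over $\cO_{X,y}^q$. By duality, every $q^{-1}$-linear map on $\cO_{X,y}$ has the form $\Tr(w\cdot{-})$. Writing $w=\sum w_\alpha^qu_\alpha v^\alpha$, we find $\Tr(wf)=\sum w_\alpha f_\alpha$. This is (c).
\end{proof}

To explain what comes next, here is the conclusion one can draw immediately.

\begin{example}
\label{ex.Easy}
Suppose that $y\in Z_s$, that $q\gg0$, and that $g_s(f)>q\bigl(n+(r+1+nj_1)s\bigr)$. Since $g_s(v_i)\geq-sj_1$, part (b) gives $g_s(f_\alpha)>0$. So every $f_\alpha$ vanishes at $y$, and $f\in\fm_y^{[q]}$ by (c).
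\end{example}

The term $nj_1$ makes this useless for effective purposes, since $j_1$ is what we want to bound. It appears because $g_s$ can be negative on the coordinates $v_i$. Suppose however that $h$ is an order function which is positive on $\fm_y$. Then $h+\eta g_s$ is positive on the $v_i$ for small $\eta>0$, and the term disappears. We will compare $h$ with $h+\eta g_s$ for an extremal choice of $h$.

\section{Order functions and base loci}
\label{sec.Base}

\subsection{Two estimates for Hilbert functions}

\begin{lemma}
\label{lem.Hilbert}
There is an integer $i_0$ with the following property. If $W\subseteq X$ is a subvariety of dimension $d\geq1$ and $i\geq i_0$ is a multiple of $j_1$, then the image of $R_i\to H^0(W,iL|_W)$ has dimension at least $\mu^d(i-i_0)^d/d!$.
\end{lemma}

\begin{proof}
Choose $u_0,\dots,u_d\in R_{j_1}$ with no common zero on $W$. Then $k(W)$ has degree $j_1^d(L^d\cdot W)$ over the purely transcendental field $K_0=k(u_1/u_0,\dots,u_d/u_0)$. This degree is at least $D=\lceil(\mu j_1)^d\rceil$.

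Consider the $K_0$-span in $k(W)$ of the $l$-fold products of elements of $R_{j_1}/u_0$. These spans increase with $l$. If two consecutive ones agree, they form a subfield, which is all of $k(W)$ by very ampleness. Hence $R_{Dj_1}/u_0^D$ contains $D$ elements which are linearly independent over $K_0$ in $k(W)$. Multiplying by monomials in $u_0,\dots,u_d$, we see that for $l\geq D$ the image of $R_{lj_1}$ has dimension at least
\[
D\binom{l-D+d}{d}\geq\frac{\mu^d(lj_1-Dj_1)^d}{d!}.
\]
So $i_0=j_1\lceil(\mu j_1)^n\rceil$ works.
\end{proof}

Choose $n+1$ elements of $R_{j_1}$ without common zeros. They make $R$ a finite graded module over a polynomial ring $P$ in $n+1$ variables of degree $j_1$. Say that it is generated in degrees at most $j_2$. Since $e/6<1/2$, we can fix a multiple $N>\max\{i_0,j_2\}$ of $j_1$ so large that the integers $\nu_d=\lceil\mu dN/6\rceil$ satisfy
\begin{equation}
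\label{eq.N}
\frac{e(\nu_d+d)}{\mu(dN-i_0)}<\frac12\qquad\text{for }d=1,\dots,n.
\end{equation}

\begin{definition}
For an order function $h$ on $B$, set
\[
Y(h)=\sum_{j\geq0}\sum_l e^{-(j+\lambda_l(h,R_j))/N}.
\]
\end{definition}

We have $1\leq Y(h)<\infty$, and $h'\geq h$ implies $Y(h')\leq Y(h)$. In the situation of Lemma \ref{lem.Limit} we have $Y(h)\leq\lim Y(h_i)$, as one sees from the finite partial sums.

\begin{lemma}
\label{lem.MeanDegree}
For every order function $h$,
\[
\sum_{j\geq 0}\sum_l j\,e^{-(j+\lambda_l(h,R_j))/N}\leq(n+2)N\,Y(h).
\]
\end{lemma}

\begin{proof}
We claim that every homogeneous ideal $J\subseteq R$ satisfies
\[
\sum_j j\,e^{-j/N}\dim(R/J)_j\leq(n+2)N\sum_je^{-j/N}\dim(R/J)_j.
\]
The $P$-module $R/J$ has a finite filtration with quotients $(P/I)(-j')$, where $0\leq j'\leq j_2<N$. We may replace each $I$ by a monomial ideal with the same Hilbert function. Give a monomial of degree $j$ outside $I$ the mass $e^{-j/N}$. If all exponents but one are fixed, the remaining one runs over an initial segment of $\mathbb Z_{\geq0}$. Its mean contribution to the degree is therefore at most $j_1/(e^{j_1/N}-1)\leq N$. Adding the contributions of the $n+1$ variables and the shift $j'$ proves the claim.

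Now apply the claim to $J=\bigoplus_j(R_j\cap\fa_t)$, for which $\dim(R/J)_j$ is the number of jumps on $R_j$ less than $t$. Integrating against $N^{-1}e^{-t/N}dt$ over $t>0$ gives the lemma.
\end{proof}

\subsection{Cutting down the support}

\begin{proposition}
\label{prop.Cut}
Suppose that $h$ has weight at most $A$ and that $y$ lies on a positive dimensional irreducible component $W$ of $\Supp h$. Then there is an order function $h'\geq h$, of weight at most some $A'$, such that $y\in\Supp h'$ and
\[
A'+\frac{13}{\mu}\log Y(h')<A+\frac{13}{\mu}\log Y(h).
\]
\end{proposition}

\begin{proof}
Let $\fp$ be the ideal of $W$, let $d=\dim W$, and write $\nu=\nu_d$. By Lemma \ref{lem.Localize} we may replace $h$ by $h_{\fp}$. Then $\fa_{>0}=\fp$, and each $\fa_\lambda/\fa_{>\lambda}$ is a torsion-free $B/\fp$-module.

Let $E_{j,\lambda}$ be the image of $R_j\cap\fa_\lambda$ in $\fa_\lambda/\fa_{>\lambda}$, and let $D_{j,\lambda}$ be its dimension. Let $\mathcal E_{j,\lambda}$ be the $B/\fp$-submodule it generates, and let $\rho_{j,\lambda}$ be the rank of this module. With $w_{j,\lambda}=e^{-(j+\lambda)/N}$, we have $Y(h)=\sum w_{j,\lambda}D_{j,\lambda}$.

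Choose $\rho_{j,\lambda}$ elements of $E_{j,\lambda}$ which are independent over $k(W)$, and multiply them by $R_{dN}$. Lemma \ref{lem.Hilbert}, applied to the closure of $W$, gives
\[
D_{j+dN,\lambda}\geq\rho_{j,\lambda}\,\frac{\mu^d(dN-i_0)^d}{d!}.
\]
Put $\gamma=(\nu+d)^d/d!$. Since $w_{j,\lambda}=e^dw_{j+dN,\lambda}$, it follows from \eqref{eq.N} that
\[
\gamma\sum w_{j,\lambda}\rho_{j,\lambda}\leq\Bigl(\frac{e(\nu+d)}{\mu(dN-i_0)}\Bigr)^dY(h)<\frac{Y(h)}2.
\]
Hence there is a finite set $\Sigma$ of pairs $(j,\lambda)$ such that
\begin{equation}
\label{eq.Half}
\sum_{(j,\lambda)\in\Sigma}w_{j,\lambda}(D_{j,\lambda}-\gamma\rho_{j,\lambda})\geq\frac{Y(h)}2.
\end{equation}
The ideals $\fa_{>\lambda}$ are finitely generated. So for all sufficiently small $\delta>0$ we have $\fa_{>\lambda}=\fa_{\lambda+\nu\delta}$ for every $(j,\lambda)\in\Sigma$.

Let $W^\circ\subseteq W$ be a dense open set on which $W$ is smooth and the $\mathcal E_{j,\lambda}$, for $(j,\lambda)\in\Sigma$, are locally free. Fix $z\in W^\circ$. Let $\fn\subseteq\cO_{X,z}$ be generated by $d$ elements lifting a regular system of parameters of $\cO_{W,z}$. Apply Lemma \ref{lem.Sum} to $h$ and $\delta\ord_{\fn}$, and then Lemma \ref{lem.Localize} at the maximal ideal of $z$. We obtain an order function $h_z\geq h+\delta\ord_{\fn}$ of weight at most $A+d\delta$, whose support contains $z$. It satisfies $h_z(uf)=h_z(f)$ whenever $u(z)\neq0$.

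Let $(j,\lambda)\in\Sigma$. The submodule $\fn^\nu(\mathcal E_{j,\lambda})_z$ has codimension $\rho_{j,\lambda}\binom{\nu+d-1}{d}\leq\gamma\rho_{j,\lambda}$ in $(\mathcal E_{j,\lambda})_z$. So it meets $E_{j,\lambda}$ in a subspace of dimension at least $D_{j,\lambda}-\gamma\rho_{j,\lambda}$. If the class of $f\in R_j\cap\fa_\lambda$ lies in this subspace, then
\[
uf\in(\fn^\nu\cap B)\,\fa_\lambda+\fa_{>\lambda}
\]
for some $u\in B$ with $u(z)\neq0$. Therefore $h_z(f)\geq\lambda+\nu\delta$.

Extend bases of these subspaces to bases of all the $E_{j,\lambda}$, and lift them to bases of the $R_j$. For any basis $(f_l)$ of $R_j$, the number of $l$ with $h_z(f_l)\geq t$ is at most the number of jumps of $h_z$ on $R_j$ that are at least $t$. So \eqref{eq.Half} yields
\[
Y(h_z)\leq Y(h)-(1-e^{-\nu\delta/N})\frac{Y(h)}2=\frac{1+e^{-\nu\delta/N}}2\,Y(h).
\]

Now let $z$ vary, with $\delta$ fixed. Choose an ultrafilter on the set of points of $W^\circ$ which contains every dense open subset. A function vanishing at almost all $z$ vanishes on $W$, and hence at $y$. Lemma \ref{lem.Limit} gives $h'\geq h$ of weight at most $A'=A+d\delta$, with $y\in\Supp h'$, for which $Y(h')$ obeys the same bound. Finally, the function
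\[
\delta\longmapsto d\delta+\frac{13}{\mu}\log\frac{1+e^{-\nu\delta/N}}2
\]
vanishes at $0$, and its derivative there is $d-13\nu/(2\mu N)\leq-d/12$. So it is negative for small $\delta>0$.
\end{proof}

\subsection{Vanishing along the base locus}

We can now replace the term $nj_1$ of Example \ref{ex.Easy} by $13(n+2)/\mu$.

\begin{theorem}
\label{thm.Base}
With notation as in Setting \ref{set.Main}, suppose that $s>0$ and that $f$ is a section with $g_s(f)>q(n+\kappa s)$. Then the local equations of $f$ lie in $\mathcal I_{Z_s}^{[q]}$.
\end{theorem}

\begin{proof}
Write $g=g_s$, and suppose that the statement fails for $f_0$ and $q_0$. Then there are an affine open set $U=\operatorname{Spec}B$, a point $y\in Z_s\cap U$ and a $q_0^{-1}$-linear map $\phi_0$ such that $\phi_0(f_0)$ does not vanish at $y$. Put $\theta_0=g(f_0)/q_0$, and choose $\theta$ with
\[
n+\kappa s<\theta<\theta_0.
\]
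Call a triple $(h,A,a)$ \emph{admissible} if $h$ is an order function of weight at most $A$ with $y\in\Supp h$, the number $a$ is non-negative, and $h(f)\geq a\,g(f)$ for all non-zero sections $f$. For instance, $(\ord_y,n,0)$ is admissible. We consider the functional
\[
\Phi(h,A,a)=A+\frac{13}\mu\log Y(h)-\theta a.
\]

We first show that $\Phi$ has a minimum. For an admissible triple,
\[
0=h(\phi_0(f_0))\geq h(f_0)/q_0-A\geq\theta_0a-A.
\]
Thus $a\leq A/\theta_0$ and $\Phi\geq(1-\theta/\theta_0)A\geq 0$. So $A$ and $a$ are bounded along a minimizing sequence. Lemma \ref{lem.Limit}, applied to this sequence with a non-principal ultrafilter and with all $z_i=y$, produces an admissible triple $(h,A,a)$ at which $\Phi$ is minimal.

By Proposition \ref{prop.Cut}, the point $y$ is isolated in $\Supp h$. Replacing $h$ by $h_{\fm_y}$, which gives another minimizer, we may assume that $h$ is positive on $\fm_y$. Choose $v_1,\dots,v_n\in R_{j_1}$ forming a regular system of parameters at $y$. For a section $f$, put
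\[
\psi(f)=h(f)+\eta\,g(f),
\]
where $\eta>0$ is so small that $\psi(v_i)\geq0$ for all $i$. Let $\fc_t\subseteq\cO_{X,y}$ be the ideal generated by the sections $f$ with $\psi(f)\geq t$. Then $\fc_t\fc_{t'}\subseteq\fc_{t+t'}$, and $\fc_t=\cO_{X,y}$ for $t\leq0$. If a section $f$ does not vanish at $y$, then $h(f)=0$, and also $g(f)\leq0$ because $y\in Z_s$. Thus $\fc_t$ is a proper ideal for $t>0$. It follows that
\[
h'(u)=\sup\{t:u\in\fc_t\}
\]
is an order function on $B$ with $y\in\Supp h'$.

We claim that $h'$ has weight at most
\[
A'=A+\eta\bigl(n+(r+1)s\bigr).
\]
First let $q\gg0$. Given a section $f$ with $\psi(f)\geq t$, let $f_\alpha$ be as in Lemma \ref{lem.Trace}. By parts (a) and (b) of that lemma,
\[
\psi(f_\alpha)\geq\frac{\psi(v^\alpha f)}q-A'\geq\frac tq-A'.
\]
By part (c), $\phi(f)\in\fc_{t/q-A'}$ for every $q^{-1}$-linear map $\phi$ on $\cO_{X,y}$. This applies in particular to the maps $\phi(w\cdot{-})$ with $w\in\cO_{X,y}$, so $\phi(\fc_t)\subseteq\fc_{t/q-A'}$. The same inclusion then holds for arbitrary $q$. Indeed, if $u\in\fc_t$, then $u^Q\in\fc_{Qt}$ and $\phi(u)=\phi\chi_Q(u^Q)$, and we may take $Q\gg0$. This proves the claim.

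On sections we have $h'\geq\psi\geq(a+\eta)g$, so $(h',A',a+\eta)$ is admissible. On $R_j$ we also have $h'\geq h-\eta sj$. Therefore, by Lemma \ref{lem.MeanDegree},
\[
\log Y(h')\leq\log\sum_{j,l}e^{\eta sj/N}e^{-(j+\lambda_l(h,R_j))/N}\leq\log Y(h)+(n+2)s\eta+O(\eta^2).
\]
Altogether,
\[
\Phi(h',A',a+\eta)\leq\Phi(h,A,a)+\eta(n+\kappa s-\theta)+O(\eta^2).
\]
For small $\eta$ this contradicts minimality.
\end{proof}

\section{Seshadri constants}
\label{sec.Seshadri}

We now compare the lower bound on vanishing along $Z_s$ given by Theorem \ref{thm.Base} with the number of conditions imposed at $x$. The resulting estimate takes the place of Helmke's bound on the multiplicity of a log canonical center \cite{He}.

\begin{proposition}
\label{prop.Count}
Suppose that $1\leq d<n$ and $s,\zeta>0$. Assume that $\dim Z_s\geq d$ and that $\dim Z_{s+i\zeta}<d+i$ for $i=1,\dots,n-d$. Then
\[
\mu^d\leq e^{3d+\kappa s}\,s^d\,(n/d)^{s/\zeta}.
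\]
\end{proposition}

\begin{proof}
Put $c=n-d$ and $A=n+\kappa s$. Let $V\subseteq Z_s$ be a subvariety of dimension $d$, and let $(\cO,\fm)$ be the local ring of $X$ at its generic point.

\smallskip
\emph{Step 1: a system of parameters.}
We choose sections $b_c,b_{c-1},\dots,b_1$ such that $g_{s+i\zeta}(b_i)>0$ and the common zero locus of $b_c,\dots,b_i$ has dimension less than $d+i$. Suppose that $b_c,\dots,b_{i+1}$ have been chosen. No $(d+i)$-dimensional component of their zero locus lies in $Z_{s+i\zeta}$. So on each such component, some section with $g_{s+i\zeta}>0$ is not identically zero. Raise these sections to a common degree, and let $b_i$ be a general linear combination.

After passing to powers, we may assume that all $b_i$ lie in one space $R_m$, with $mL$ very ample. Then $g_s(b_i)>im\zeta$. In particular the $b_i$ vanish on $V$, and they form a system of parameters of $\cO$.

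Choose $u_0,\dots,u_d\in R_m$ with no common zero on $V$. The ring $\cO$ contains the field $K_0=k(u_1/u_0,\dots,u_d/u_0)$, and $[k(V):K_0]\geq(\mu m)^d$. Let $S_l\subseteq\cO$ be the $K_0$-span of $R_{lm}/u_0^l$ for $l\geq0$, and put $S_l=0$ for $l<0$. Writing $b_i$ also for $b_i/u_0$, we have
\[
S_{l-1}\subseteq S_l\quad\text{and}\quad b_iS_{l-1}\subseteq S_l.
\]
The ring $\cO$ is a localization of $\bigcup_lS_l$, and $\cO/(b_1,\dots,b_c)$ is finite dimensional over $K_0$. A subalgebra of a finite dimensional algebra contains the inverse of each unit that lies in it. Hence there is an $l_0$ with
\begin{equation}
\label{eq.Span}
S_{l_0}+(b_1,\dots,b_c)=\cO.
\end{equation}

Let $\fb_t\subseteq\cO$ be the ideal generated by the local equations of the sections $f$ with $g_s(f)\geq t$. It is the unit ideal for $t\leq0$. For $t>0$ it is $\fm$-primary, and its colength is $O(t^c)$ as $t\to\infty$. Given $\eta>0$ and a $K_0$-subspace $M\subseteq\cO$, set
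\[
I(M)=\int_0^\infty\eta e^{-\eta t}\dim_{K_0}\frac{M+\fb_t}{\fb_t}\,dt.
\]

\smallskip
\emph{Step 2: a lower bound for $I(\cO)$.}
By Theorem \ref{thm.Base}, we have $\fb_t^i\subseteq\fb_{it}\subseteq\fm^{[q]}$ whenever $it>qA$. Theorem \ref{thm.TW} gives $\length(\cO/\fb_t)\geq(ct/A)^c/c!$. Since $c\log(c/A)\geq c-A=-d-\kappa s$, we conclude that
\begin{equation}
\label{eq.Lower}
I(\cO)\geq(\mu m)^d(c/A)^c\eta^{-c}\geq(\mu m)^de^{-d-\kappa s}\eta^{-c}.
\end{equation}

\smallskip
\emph{Step 3: an upper bound for $I(S_l)$.}
Let $l\geq 0$ and $l'\geq1$. Choose elements of $R_{lm}$ which give a $K_0$-basis of $(S_l+\fb_t)/\fb_t$, and multiply them by the $\binom{l'+d}{d}$ monomials of degree $l'$ in $u_0,\dots,u_d$. No non-trivial $k$-linear combination of these products has its local equation in $\fb_t$. So each such combination has order less than $t+sm(l+l')$ at $x$. Counting jets at $x$, we find
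\[
\frac{(l')^d}{d!}\dim_{K_0}\frac{S_l+\fb_t}{\fb_t}\leq\frac{\bigl(t+sm(l+l')+n\bigr)^n}{n!}.
\]
Integrating,
\begin{equation}
\label{eq.Upper}
I(S_l)\leq d!\,(l')^{-d}\,\eta^{-n}\,e^{\eta(sm(l+l')+n)}.
\end{equation}

\smallskip
\emph{Step 4: comparison of $I(S_l)$ with $I(\cO)$.}
Put $M_i(l)=K_0[b_1,\dots,b_i]\cdot S_l$, so that $M_0(l)=S_l$. By \eqref{eq.Span}, the space $M_c(l)$ surjects onto every $\cO/\fb_t$ when $l\geq l_0$. Thus $I(M_c(l))=I(\cO)$ for such $l$.

We have $M_i(l)=M_{i-1}(l)+b_iM_i(l)$. Hence multiplication by $b_i$ induces a surjection
\[
\frac{M_i(l)+\fb_{t-im\zeta}}{M_{i-1}(l-1)+\fb_{t-im\zeta}}\longrightarrow\frac{M_i(l)+\fb_t}{M_{i-1}(l)+\fb_t}.
\]
Take dimensions and integrate. With $\pi_i=e^{-\eta im\zeta}$, this gives
\[
I(M_i(l))-I(M_{i-1}(l))\leq\pi_i\bigl(I(M_i(l))-I(M_{i-1}(l-1))\bigr).
\]
Rearranging and using induction on $l$, we obtain
\[
I(M_{i-1}(l))\geq\sum_{a\geq0}(1-\pi_i)\pi_i^a\,I(M_i(l-a)).
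\]
Let $G_1,\dots,G_c$ be independent random variables with $\Pr(G_i=a)=(1-\pi_i)\pi_i^a$ for $a\in\mathbb Z_{\geq0}$. Combining the last inequality for $i=1,\dots,c$ yields
\begin{equation}
\label{eq.Compare}
I(S_l)\geq\Pr(G_1+\dots+G_c\leq l-l_0)\cdot I(\cO).
\end{equation}

\smallskip
\emph{Step 5: passage to the limit.}
Let $\eta\to0$, and choose $l$ and $l'$ so that
\[
\eta ml\to\frac{\log(n/d)}{\zeta},\qquad\eta ml'\to\frac ds.
\]
The variable $\eta m\zeta G_i$ converges in distribution to an exponential variable of rate $i$. A sum of independent exponential variables of rates $1,\dots,c$ has distribution function $(1-e^{-u})^c$, since both laws have Laplace transform $w\mapsto\prod_{i=1}^c i/(i+w)$. So the probability in \eqref{eq.Compare} tends to
\[
(1-d/n)^c=(1+d/c)^{-c}\geq e^{-d}.
\]
Multiply \eqref{eq.Compare} by $\eta^c$, and use \eqref{eq.Lower} and \eqref{eq.Upper}. In the limit,
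\[
(\mu m)^de^{-2d-\kappa s}\leq d!\,\Bigl(\frac{sm}d\Bigr)^de^d\,(n/d)^{s/\zeta}.
\]
Since $d!\leq d^d$, the proposition follows.
\end{proof}

It remains to choose $d$. We do so by means of the values of $s$ at which $\dim Z_s$ jumps, a variant of the successive minima of Ambro and Ito \cite{AI}.

\begin{theorem}
\label{thm.Main}
With notation as in Setting \ref{set.Main}, the Seshadri constant $\eps=\eps(L;x)$ satisfies
\[
\eps\,e^{3+\kappa\eps}\geq\frac\mu n.
\]
\end{theorem}

\begin{proof}
For $1\leq i\leq n$, let $s_i=\inf\{s>0:\dim Z_s\geq i\}$. We have $s_1>0$, since $Z_s=\{x\}$ for $s<1/j_1$. We have $s_n\geq\mu$, since $L^n\geq\mu^n$ and so, by counting jets, for $s<\mu$ there is a non-zero section with $g_s>0$. If $s<s_1$ and $C$ is a curve through $x$, then some section with $g_s>0$ does not vanish on $C$, and hence $L\cdot C\geq s\mult_xC$. Therefore $\eps\geq s_1$.

Let $\sigma=\min_is_i/i$, and choose $d$ with $s_d=d\sigma$. Then $0<\sigma\leq\eps$, so it suffices to prove that $\sigma e^{3+\kappa\sigma}\geq\mu/n$. This is clear if $d=n$. Otherwise, choose $0<\zeta<\sigma$ and then $s$ with $d\sigma<s<(d+1)\sigma-\zeta$. We have $s>s_d$, and $s+i\zeta<(d+i)\sigma\leq s_{d+i}$ for $i=1,\dots,n-d$. So Proposition \ref{prop.Count} applies. Letting $\zeta\to\sigma$, so that $s\to d\sigma$, we get
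\[
\mu^d\leq e^{3d+\kappa d\sigma}(d\sigma)^d(n/d)^d=\bigl(n\sigma e^{3+\kappa\sigma}\bigr)^d.\qedhere
\]
\end{proof}

We now derive the statements of the introduction. In all three corollaries, $L$ is an arbitrary ample divisor on $X$.

\begin{corollary}
\label{cor.Adjoint}
If $m\geq202n$, then $K_X+mL$ is ample and $\eps(K_X+mL;x)>1$ for every $x\in X$.
\end{corollary}

\begin{proof}
Put $M=K_X+mL$. By Theorem \ref{thm.MoriFujita}(a), the divisor $M-200nL$ is nef. So $M$ is ample, and $M^d\cdot V\geq(200n)^d$ for every subvariety $V$ of dimension $d$. Also $M-K_X$ is ample. Apply Theorem \ref{thm.Main} to $M$ with $r=1$ and $\mu=200n$, so that $\kappa\leq2+39/200$. If $\eps(M;x)\leq1$, we would get $200\leq e^{5.195}<181$.
\end{proof}

\begin{corollary}
\label{cor.Slope}
If $\tau\geq0$ is a real number and $\tau L-K_X$ is nef, then
\[
\eps(L;x)>\frac1{\tau+55n}\quad\text{for every }x\in X.
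\]
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm.Main} with $r=\lfloor\tau\rfloor+1$ and $\mu=1$. Then $\kappa\leq\tau+13n+28\leq\tau+55n$. If $\eps(L;x)\leq1/(\tau+55n)$, we would get $1/n\leq e^4/(55n)$. But $e^4<55$.
\end{proof}

\begin{corollary}
\label{cor.VeryAmple}
The following divisors are very ample:
\begin{itemize}
\item[(i)] $(2n+1)K_X+404n^2L$;
\item[(ii)] $K_X+mL$ for $m\geq 2n(\tau+55n)$, if $\tau\geq0$ and $\tau L-K_X$ is nef;
\item[(iii)] $mK_X$ for $m\geq 113n^2$, if $K_X$ is ample;
\item[(iv)] $mL$ for $m\geq 110n^2$, if $-K_X$ is nef.
\end{itemize}
\end{corollary}

\begin{proof}
In each case we write the divisor as $K_X+M$ and check that $\eps(M;x)>2n$ for all $x$, so that Theorem \ref{thm.MS} applies. In (i) we have $M=2n(K_X+202nL)$, and we use Corollary \ref{cor.Adjoint}. In (ii) we have $M=mL$, and we use Corollary \ref{cor.Slope}. Part (iii) is the case $L=K_X$, $\tau=1$ of (ii), since $113n^2-1\geq2n(1+55n)$. In (iv) we have $M=mL-K_X$, so $\eps(M;x)\geq m\,\eps(L;x)$, and we use Corollary \ref{cor.Slope} with $\tau=0$.
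\end{proof}

\section{Further comments}
\label{sec.Comments}

The examples of \cite{GZZ} limit these results in two ways. First, the conclusion of Corollary \ref{cor.Adjoint} cannot be strengthened to global generation, whatever the bound on $m$. Second, the term $\tau$ cannot be dropped from Corollary \ref{cor.Slope}. A lower bound for $\eps(L;x)$ depending only on $n$ would, by Theorem \ref{thm.MS}, give a bound of Fujita type.

When $\tau$ is at most linear in $n$, for instance when $L=K_X$ or when $-K_X$ is nef, Corollary \ref{cor.Slope} gives a bound of order $1/n$ at every point. This is the order of the bound that Ein, K\"uchle and Lazarsfeld proved at very general points in characteristic zero \cite{EKL}.

We have not tried to optimize the constants. The example of $\mathbb P^n$ shows that $202n$ cannot be replaced by anything smaller than $n+2$, even if one asks only for Seshadri constants at least $1$. Our argument does not reach this value.

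\begin{question}
Is $\eps(K_X+(n+2)L;x)\geq1$ for every ample divisor $L$ on a smooth projective $n$-fold $X$ in characteristic $p>0$ and every $x\in X$?
\end{question}

\end{document}
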